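# Mott, Landau–Zener, and the heating law of periodically driven Anderson insulators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a one-dimensional Anderson insulator, initially in its ground state, in a uniform electric field of amplitude $E$ and low frequency $\omega$. Liu, Chalker, Khemani and Sondhi proposed four regimes of response for this system and estimated the order of magnitude of the absorbed energy. We prove an asymptotically exact law, valid at any disorder strength, from the linear response side of their first boundary up to fields that are only logarithmically small in $\omega$. The energy absorbed per site is $\rho^2\xi\omega^3$ times a universal function of one scaled field and the number of periods. Outside a very small set of frequencies, the law holds up to infinite time. It gives sine-integral saturation at weak drive and a cubic law with explicit coefficients at strong drive. It also shows that the proposed perturbative and adiabatic non-linear regimes are a single regime of heating.

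## I. Introduction

An isolated Anderson insulator carries no direct current, but it absorbs energy from an oscillating field. Mott traced this absorption to rare resonant pairs of localized states [1,2]. In one dimension they give the conductivity

$$\sigma(\omega)\sim\omega^2\ln^2(1/\omega).\tag{1}$$

Without a bath the pairs saturate, so Eq. (1) describes only weak fields and short times.

Liu, Chalker, Khemani and Sondhi [3] asked what replaces it. Let $\rho$ be the density of states and $\xi$ the localization length, and set ${\cal E}=E\xi^2\rho$ and $\Omega=\omega\xi\rho$. They proposed four regimes: linear response, perturbative non-linear response, adiabatic non-linear response and enhanced dissipation. The boundaries lie at ${\cal E}\sim\Omega/\ln(1/\Omega)$, ${\cal E}\sim\Omega$ and ${\cal E}\sim1/\ln(1/\Omega)$. Their estimate for the energy absorbed at long times in a chain of length $L$, supported by simulations, is

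$$\frac{\Delta E(\infty)}{L}\sim\frac1{\rho\xi^2}\begin{cases}{\cal E}\Omega^2\ln(1/\Omega),&{\cal E}\ll\Omega/\ln(1/\Omega),\\ {\cal E}^3\ln^3(1/\Omega),&{\cal E}\gg\Omega .\end{cases}\tag{2}$$

Here we replace Eq. (2) by a theorem about the lattice model. It fixes the coefficients, the crossover between the two lines and the dependence on time. The reduction to independent pairs is proved, including at infinite time, where an arbitrarily slow leak of energy would invalidate it. We also find that the boundary ${\cal E}\sim\Omega$ does not mark a change in the mechanism of heating. The theorem does not reach the enhanced dissipation regime.

Section II states the result, Sec. III proves it, and Sec. IV discusses its scope. Two technical estimates are proved in Appendices A and B.

The physical picture comes from Ref. [3] and from related work on slow perturbations of localized systems [4–7]. Malla and Raikh [8] computed ensemble averages of Rabi oscillations for independent and dipole-coupled two-level systems. In linear response, Kirsch, Lenoble and Pastur [9] developed a systematic pair expansion. Klein, Lenoble and Müller [10] proved an upper bound of the form (1) with one extra logarithm, and we borrow their use of eigenvalue-counting estimates. Localization of Floquet states was proved at strong disorder for local drives by Soffer and Wang [11] and for global drives by Ducatez and Huveneers [12]. We need a quantitative variant as a tool. None of these works determines the non-linear absorbed energy of the lattice model, which is our subject.

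## II. Overview

We set $\hbar$, the charge, the hopping and the lattice spacing to one. On an open chain $\Lambda$ of $L$ sites, let

$$H(t)=H+EX\sin\omega t,\qquad (H\psi)(x)=-\psi(x+1)-\psi(x-1)+V_x\psi(x),$$

where $X$ is the position. The $V_x$ are independent, with a common probability density $\mu$ that is bounded, has compact support and has finitely many discontinuities. This includes the box distribution of Ref. [3], with any width. We put the Fermi energy at zero, assume that $\rho>0$ there, and define $1/\xi$ as the Lyapunov exponent there.

Let $P$ project onto the negative-energy states of $H$, and let $U$ be the propagator over one period $T=2\pi/\omega$. The mean energy absorbed by free fermions after $n$ periods, and its running average, are

$$\Delta E_n=\mathbb E\,{\rm Tr}\,H\,(U^nPU^{-n}-P),\qquad \overline{\Delta E}_N=\frac1N\sum_{n=1}^N\Delta E_n .$$

A bar always denotes this average over $n$. The limit $N=\infty$ gives the Floquet late-time state.

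The answer is expressed through the two-level problem

$$i\partial_\theta\psi=\tfrac12\left[(u+a\sin\theta)\sigma_z+v\sigma_x\right]\psi .\tag{3}$$

Let $p_n(u,v,a)$ be the probability that its ground state at $\theta=0$ is found excited at $\theta=2\pi n$. With $\Delta=\sqrt{u^2+v^2}$, define

$$\phi_n(a)=\int_{-\infty}^\infty du\int_0^\infty\frac{dv}{v}\,\Delta^2\,p_n(u,v,a),\qquad \Phi_N=\overline\phi_N .\tag{4}$$

The relevant length and scaled field are

$$r_*=\frac\xi2\ln\frac1{\omega(\omega+E)},\qquad a_*=\frac{Er_*}{\omega}.$$

To leading order, $r_*$ is the Mott length for $E<\omega$ and the Landau–Zener length $\xi r_c$ of Ref. [3] for $E>\omega$.

**Theorem.** *There are constants $K,c>0$, depending only on $\mu$, such that for every $a_0>0$, as $\omega\to0$,*

$$\boxed{\ \frac{\overline{\Delta E}_N}{L}=\rho^2\xi\,\omega^3\,\Phi_N(a_*)\,[1+o(1)]\ }\tag{5}$$

*uniformly in $L\ge1/\omega$, in fields with $a_*\ge a_0$ and $E\le[\ln(1/\omega)]^{-K}$, and in $N$, in each of two cases.*

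*(i) The frequency is arbitrary and $N\le\exp[(E+\omega)^{-c}]$.*

*(ii) $1\le N\le\infty$, and $\omega$ avoids an exceptional set. This set depends on $E$ but not on $L$ or $N$, and it fills a fraction at most $\exp[-(E+\omega)^{-c}]$ of each octave of frequency.*

Equation (5) has a simple reading. Resonant pairs are uniformly distributed in their two energies and in the logarithm of their tunneling amplitude, with density $\rho^2\xi$. One factor of $\Delta$ in Eq. (4) is the energy of a transition. The other is the range of mean energies for which the pair holds exactly one particle.

Both limits of the scaling function are explicit. As $a\to0$, uniformly in $n$,

$$\phi_n(a)=\frac{\pi a}{2}\left[{\rm Si}(\pi an)+o(1)\right],\qquad {\rm Si}(x)=\int_0^x\frac{\sin y}{y}\,dy .\tag{6}$$

As $a\to\infty$, uniformly in $N$, we have $\Phi_N(a)=c_Na^3[1+o(1)]$, with

$$c_1=\tfrac23\ln2\approx0.46,\qquad c_\infty=\frac2{3\pi}\int_0^\infty\sqrt{e^{-x}(1-e^{-x})}\,\frac{dx}x\approx0.45 .\tag{7}$$

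Three consequences follow.

First, differencing Eq. (5) gives $\Delta E_n$ at any fixed $n$. At small $a_*$ and stroboscopic times, the result is

$$\Delta E(t)/L\simeq\tfrac\pi2\rho^2\xi\omega^2Er_*\,{\rm Si}(Er_*t/2).$$

Its initial slope is Mott's law. The energy then overshoots its final value by 18% at $t=2\pi/Er_*$. The coefficient in the first line of Eq. (2) is $\pi^2/4$.

Second, at large $a_*$ the energy per site is $c_N\rho^2\xi(Er_*)^3$. After one period it is already within 4% of its infinite-time average.

Third, the whole perturbative window $\Omega/\ln(1/\Omega)\ll{\cal E}\ll\Omega$ of Ref. [3] has $a_*\gg1$. Absorption there is dominated by Landau–Zener crossings with transition probabilities of order one, and it obeys the same law as for ${\cal E}\gg\Omega$. The extra boundary arose from solving the crossing condition ${\cal E}r=e^{-r}$ only to leading logarithmic order. Its exact solution meets the Mott length at ${\cal E}=\Omega/\ln(1/\Omega)$, which is the first boundary.

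## III. Detailed analysis

We first reduce the chain to finite boxes, and then each box to one pair of levels. We next analyze the pair and finally count the pairs. It suffices to prove Eq. (5) along sequences $\omega\to0$ on which $a_*$ and $N$ converge in $(0,\infty]$.

### A. Scales and static estimates

Let $s=E+\omega_+$, where $\omega_+$ is $\omega$ rounded up to a power of two. Define

$$\ell=\lfloor s^{-\beta}\rfloor,\qquad \eta=s^{1-\nu},\qquad g=s^{4\nu},\qquad\epsilon=s^{1/2}.$$

We choose $\nu$ small, then $\beta\ll\nu$, and finally $K$ large. Constants $C,c$ may change from line to line.

We write $A\prec B$ for $A\le\ell^CB$, and $\tilde O(B)$ for $O(g^{-C}|B|)$, with absolute exponents $C$. A quantity is *negligible* if it is at most $\exp(-s^{-c})$, with $c$ independent of $K$. Since $\ln(1/\omega)\le Cs^{-1/K}$, negligible quantities absorb every power of $1/\omega$, and $r_*\ll\sqrt\ell$.

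Lemma 3 below shows that the right side of Eq. (5) is at least a constant times $s^3$. Errors $\prec s^{3+\nu}$ in the energy can therefore be dropped.

We use four known results about the undriven model.

**(S1)** For nested intervals $I_1\subset\dots\subset I_k$ and a finite set of sites $B$, the probability that each $I_j$ contains at least $j$ eigenvalues of $H_B$ is at most $\prod_j(\|\mu\|_\infty|I_j||B|)$ [13].

**(S2)** Uniformly in the interval and the energy, the eigenstates and Green function obey [14]

$$\mathbb E\sum_j|\varphi_j(x)\varphi_j(y)|\le Ce^{-c|x-y|},\qquad \mathbb E|G(x,y)|^{1/4}\le Ce^{-c|x-y|}.$$

Hence $P(x,y)$ decays exponentially in mean. By the resolvent identity, so does the effect on $P\delta_x$ of cutting the chain far from $x$.

**(S3)** Let $M_n$ be a product of $n$ independent zero-energy transfer matrices. For each $\delta>0$, uniformly in unit vectors $e,e'$, the probability that $\big|\ln|\langle e',M_ne\rangle|-n/\xi\big|>\delta n$ is at most $Ce^{-cn}$ [15].

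**(S4)** Let $\varphi$ be a continuous, compactly supported function of a direction and a real number, and let $e\neq0$. As $S\to\infty$,

$$\sum_n\mathbb E\,\varphi\big([M_ne],\ln\|M_ne\|-S\big)\to\xi\iint\varphi(\vartheta,S')\,d\pi(\vartheta)\,dS',$$

where $\pi$ is the stationary law of the direction $[M_ne]$ [16]. This renewal theorem requires strong irreducibility and proximality, which hold for any non-constant independent potential.

### B. Dressed projections

In an interval we measure $X$ from the center. This changes the evolution only by a periodic phase.

**Lemma 1.** *Take an interval of at most $\ell$ sites. Let $\Pi$ be a spectral projection of $H$ whose eigenvalues are at distance at least $\Gamma\ge\eta$ from the others. There are periodic self-adjoint operators $A(t)$ and $\tilde H(t)$, and a periodic projection $Q(t)$, with these properties.*

*(a) $Q(t)$ is the spectral projection of $H(t)-A(t)$ that continues $\Pi$, and $\|A\|\prec E\omega/\Gamma$.*

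*(b) $i\dot Q=[\tilde H,Q]$. Both $\tilde H(t)-H(t)$ and its $T$-derivative at fixed $\theta=\omega t$ are negligible.*

*(c) $\|Q-\Pi\|\prec E/\Gamma$ in any norm $\|e^Y\cdot\, e^{-Y}\|$ for which $[Y,H]=0$ and $\|e^YXe^{-Y}\|\prec1$.*

*Proof.* We use the superadiabatic iteration of Ref. [17]. Set $A_0=0$. Let $Q_k$ be the Riesz projection of $H+EX\sin\theta-A_k$, and put $A_{k+1}=i\omega[\partial_\theta Q_k,Q_k]$. Then $Q_k$ is transported exactly by $H(t)+A_{k+1}-A_k$.

Take the contour at distance $\Gamma/2$ from the eigenvalues belonging to $\Pi$. For perturbations of norm at most $\Gamma/4$, the Riesz projection has Lipschitz constant $C\ell/\Gamma$, in any of the stated norms. Cauchy's estimate gives $\|A_1\|\prec E|\omega|/\Gamma$ for $|{\rm Im}\,\theta|\le1$.

Let $k_0=\lfloor s^{-\nu/2}\rfloor$, and narrow the strip by $1/k_0$ at each step. Inductively,

$$\|A_{k+1}-A_k\|\le\frac{Ck_0|\omega|\ell}{\Gamma}\|A_k-A_{k-1}\|\le\tfrac12\|A_k-A_{k-1}\|.$$

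Stopping at $k=k_0$ gives the stated bounds. The construction is holomorphic for complex $|\omega|\le4s$, so Cauchy's estimate also bounds the $T$-derivative. ∎

### C. Reduction to a finite box

Appendix A proves the following form of Floquet localization.

**Lemma 2.** *Let $x,y\in\Lambda$ with $|x-y|\ge\ell^{1/4}$. With probability at least $1-\exp(-|x-y|^c)$, every normalized Floquet state satisfies*

$$\min\Big\{\sup_t|\psi(x,t)|,\ \sup_t|\psi(y,t)|\Big\}\le\exp(-|x-y|^c).$$

Let $B\subset\Lambda$ be an interval of $\ell$ sites. Call a site of $B$ *deep* if its distance from $\Lambda\setminus B$ exceeds $\sqrt\ell/10$. The *core* $B^\circ$ consists of the sites for which this distance exceeds $\sqrt\ell$. Except with negligible probability, the bound of Lemma 2 holds for all $x\in B$ and all allowed $y$.

Fix a deep site $x$. By normalization, each state of an orthonormal Floquet basis is of one of two kinds.

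1. It has $|\psi(y,0)|\ge1/\ell$ at some $y$ within $\sqrt\ell/20$ of $x$. There are at most $\ell^3$ such states. At all times they are negligible beyond distance $\sqrt\ell/10$ from $x$.
2. It has $|\psi(y,0)|\ge1/|x-y|$ at some more distant $y$. There are at most $|x-y|^2$ such states for each $y$, so their total weight on $x$ is negligible.

Collect the states of the first kind for all deep $x$, truncate them to $B$, and orthonormalize them. By Duhamel's formula they are eigenvectors of the box propagator $U_B$, up to negligible errors. A negligible change of $U_B$ thus gives a unitary $U'$ for which they are exact eigenvectors, with *exactly* their original eigenvalues. It follows that $(U^n-U'^n)\delta_x$ is negligible for every deep $x$, uniformly in $n\in\mathbb Z$.

For any projection $P'$, the identity $|H|=H(1-2P)$ gives

$${\rm Tr}\,H(P'-P)=\sum_x\big\||H|^{1/2}(P'-P)\delta_x\big\|^2 .\tag{8}$$

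Take $P'=U^nPU^{-n}$. By the preceding argument and (S2), each term with $x\in B^\circ$ can be evaluated in $B$ using $U'$, with negligible error.

From now on $H$ and $P$ refer to $B$. Define

$$\delta P_n=U'^nPU'^{-n}-P,\qquad \|Y\|_H^2={\rm Tr}\,Y^\dagger|H|Y\le\ell\,\|Y\|\,\|HY\|.$$

The terms of Eq. (8) are non-negative. We obtain an upper bound by covering $\Lambda$ with cores, and a lower bound by packing it with disjoint boxes. Each uses $[1+o(1)]L/\ell$ boxes. It therefore suffices to prove

$$\mathbb E\,\overline{\|\delta P_n\|_H^2},\quad\mathbb E\,\overline{\|\delta P_n1_{B^\circ}\|_H^2}\ =\ \ell\rho^2\xi\omega^3\Phi_N(a_*)[1+o(1)]\tag{9}$$

for any unitary $U'$ negligibly close to $U_B$.

### D. Levels away from the Fermi energy

Divide the spectrum of $H$ into clusters by cutting at every gap of width $\Gamma\ge\eta$. Each cluster has width at most $\ell\eta$. For one of these gaps, let $\Pi$ project onto the levels below it, and let $\Pi'=Q(0)$ be given by Lemma 1.

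We claim that $U'^n\Pi'U'^{-n}-\Pi'$ is negligible for all $n\le N$. In case (i) this follows by adding $n$ negligible errors, provided the constant $c$ in the theorem is small enough.

In case (ii), let $\tilde U$ be the one-period propagator of $\tilde H$. It commutes with $\Pi'$. Its eigenphases form two families, one in the range of $\Pi'$ and one in the complement, and they can be chosen analytic in $T$.

By the Hellmann–Feynman formula, the $T$-derivative of an eigenphase is the period average of $\langle\tilde H+T\partial_T\tilde H\rangle$. By Lemma 1, these averages differ by at least $\Gamma/2$ between the families, and they are bounded by $C$. A difference of two phases from different families is therefore within $\delta$ of $2\pi\mathbb Z$ on a fraction at most $C\delta/\Gamma$ of an octave.

Take $\delta$ to be the square root of a negligible bound on $\|U'-\tilde U\|$. Fubini's theorem and Markov's inequality give an exceptional set of frequencies of the stated size. Outside it, the families are $\delta$-separated for every gap, except with negligible probability. Then $\Pi'$ is negligibly close to an exact spectral projection of $U'$, which proves the claim for all $n$.

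Next, Lemma 1(a) at $t=0$ gives $\|\Pi'-\Pi\|\prec E\omega/\Gamma^2$. Up to a constant and an error $O(\ell\eta)$, $H$ is a linear combination of the projections $\Pi$, with coefficients $\prec\Gamma$. Replacing each $\Pi$ by $\Pi'$ shows that

$$\|U'^{-n}HU'^n-H\|\prec\eta\qquad(n\le N).\tag{10}$$

Suppose that the gap lies within $\ell\eta$ of zero, so that its midpoint obeys $|\lambda_0|\prec\Gamma$. The function $\min(\lambda-\lambda_0,0)$ is Lipschitz, and hence Lipschitz on Hermitian matrices in the Hilbert–Schmidt norm. Applying it to $H$ and $H-A(0)$ gives $\|H(\Pi'-\Pi)\|\prec E\omega/\Gamma$. Together with Eq. (10), this yields

$$\|U'^n\Pi U'^{-n}-\Pi\|_H^2\prec E^2\omega^2/\Gamma^3 .\tag{11}$$

If no cluster has levels on both sides of zero, then $P$ is trivial or is one of these projections. By (S1), the gap around zero is smaller than $\Gamma$ with probability $\prec\Gamma^2$. This case therefore contributes $\prec s^4/\eta=s^{3+\nu}$.

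Otherwise a cluster straddles zero, which has probability $\prec\eta^2$. Write $P=\Pi+P_c$, where $\Pi$ contains the levels below that cluster. By Eq. (11), $\Pi$ again contributes $\prec s^{3+\nu}$, and the triangle inequality lets us drop it.

By Eq. (10), $P_c$ contributes $\prec\eta$ in each sample. We may thus discard any event of probability $\prec\eta^2g$, since $\eta^3g=s^{3+\nu}$. By (S1), this removes the samples with a third level in $[-g,g]$. What remains is one isolated pair.

### E. Resonant pairs

Let $\varphi_1,\varphi_2$ be the real eigenstates of the pair, and let $\Pi$ now project onto them. The weights

$$d_{xy}=[\varphi_1(x)\varphi_2(y)-\varphi_1(y)\varphi_2(x)]^2,\qquad x<y,$$

sum to one. Let $H'$ be $H$ with the sites $x,y$ deleted, and let ${\cal R}_{xy}$ be the event $\|H'^{-1}\|\le g^{-3}$. This event does not depend on $V_x$ or $V_y$.

For an isolated pair, $d_{xy}\ge g$ implies ${\cal R}_{xy}$. Indeed, restricting the range of $\Pi$ to $\{x,y\}$ then has singular values at least $\sqrt g$. Let $\chi$ be a unit eigenvector of $H'$ with eigenvalue $\lambda$, extended by zero. Then $H\chi=\lambda\chi+\chi_0$, with $\chi_0$ supported on $\{x,y\}$. Applying $\Pi$ gives $\sqrt g\|\chi_0\|\le\eta+|\lambda|$. Since $\chi$ vanishes at $x$ and $y$, we also have $\sqrt g\|\Pi\chi\|\le\|(1-\Pi)\chi\|$, so that $\|H\chi\|\ge g^{3/2}/2$. These bounds force $|\lambda|\ge g^3$.

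Conversely, on ${\cal R}_{xy}$ interlacing allows at most two levels in $(-g^3,g^3)$. The weights smaller than $g$ sum to at most $\ell^2g$. We may therefore insert $\sum d_{xy}1_{{\cal R}_{xy}}$ in the average, and require only that $H$ have two levels on opposite sides of zero, less than $\eta$ apart.

#### 1. Coordinates

Fix $x$, $y$ and all other potentials, and assume ${\cal R}_{xy}$. Put $H_f=H+fX$. Let $\psi_x(f,\lambda)$ solve $(H_f-\lambda)\psi=0$ away from $\{x,y\}$, with $\psi_x(x)=1$ and $\psi_x(y)=0$. Then

$$(H_f-\lambda)\psi_x=[V_x-\alpha_x(f,\lambda)]\,\delta_x-\tau_0(f,\lambda)\,\delta_y .$$

This defines $\alpha_x$, and $1/\tau_0$ is the determinant of $H_f-\lambda$ on the sites strictly between $x$ and $y$. Set

$$Z_x=\sum_j\psi_x(j)^2,\qquad X_x=Z_x^{-1}\sum_j j\,\psi_x(j)^2 .$$

Differentiation gives $\partial_\lambda\alpha_x=Z_x$ and $\partial_f\alpha_x=-Z_xX_x$. Define the same objects for $y$. Omitted arguments mean $f=\lambda=0$, and we put

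$$\tau=\tau_0/\sqrt{Z_xZ_y},\qquad r=X_y-X_x .$$

These functions and their derivatives are $\tilde O(1)$, as are the logarithmic derivatives of $\tau_0$.

If the pair exists, interlacing gives an eigenvalue $\lambda_x\in[-\eta,\eta]$ of $H$ with only $y$ deleted. Its eigenvector cannot vanish at $x$, so $V_x=\alpha_x(0,\lambda_x)$. The same holds for $y$. At an eigenvalue of the pair, $\tau_0^2=(V_x-\alpha_x)(V_y-\alpha_y)$, and hence $\tau_0=\tilde O(\eta)$. We use $\lambda_x,\lambda_y$ as coordinates in place of $V_x,V_y$.

#### 2. Effective Hamiltonian

Assume $\tau_0=\tilde O(\eta)$, and let $f,\lambda_x,\lambda_y$ be complex with modulus at most $4\eta$. The equation $\alpha_x(f,\lambda)=V_x$ has the solution $\lambda_x(f)=\lambda_x+fX_x+\tilde O(\eta^2)$. Let $w_x=\psi_x/\sqrt{Z_x}$, evaluated there, and define $w_y$ likewise.

The residual $(H_f-\lambda_x(f))w_x$ is $\tilde O(\tau_0)$ and is supported at $y$. So $(1-\Pi_f)w_x=\tilde O(\tau_0)$, where $\Pi_f$ is the Riesz projection of the pair. By the resolvent identity, $\psi_x^{\mathsf T}\psi_y$ is a difference quotient of $\tau_0$ in $\lambda$. Thus $w_x^{\mathsf T}w_y=\tilde O(\tau_0)$ as well.

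With $W=(w_x,w_y)$, introduce the orthonormal frame $F=\Pi_fW(W^{\mathsf T}\Pi_fW)^{-1/2}$. The preceding bounds give

$$F^{\mathsf T}H_fF=\begin{pmatrix}\lambda_x+fX_x+\tilde O(\eta^2)&-\tau[1+\tilde O(\eta)]\\-\tau[1+\tilde O(\eta)]&\lambda_y+fX_y+\tilde O(\eta^2)\end{pmatrix},\tag{12}$$

with holomorphic errors. They also give $d_{xy}=[1+\tilde O(\eta)]/Z_xZ_y$. This weight cancels the Jacobian:

$$d_{xy}\,dV_x\,dV_y=[1+\tilde O(\eta)]\,d\lambda_x\,d\lambda_y .\tag{13}$$

Define

$$u=\frac{\lambda_y-\lambda_x}\omega,\quad m=\frac{\lambda_x+\lambda_y}{2\omega},\quad v=\frac{2|\tau|}\omega,\quad a=\frac{Er}\omega,\quad b=1+a,\quad R=\frac{2\eta}\omega .$$

Section III G shows that the case $r<1$ can be discarded, so we assume $r\ge1$. Set $f=E\sin\theta$. Up to a fixed relabeling of the basis, the traceless part of Eq. (12) is $\frac\omega2(z\sigma_z+\tilde v\sigma_x)$, where

$$z=u+a\sin\theta+e_1,\qquad \tilde v=v(1+e_2).$$

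Let $\partial$ denote the derivative with respect to $\sin\theta$. For $|u|,2|m|\le R$ and $j=1,2$, Cauchy's estimates give

$$|e_1|\le\epsilon b,\qquad|\partial^je_1|\le\epsilon a,\qquad|e_2|,\ |\partial^je_2|,\ |\partial_ue_1|,\ |\partial_u\tilde v|\le\epsilon .\tag{14}$$

We call a two-level Hamiltonian *admissible* if it obeys Eq. (14) with $b\le R\le b\epsilon^{-1/4}$.

#### 3. Dynamics

Since $\partial_fF=\tilde O(1)$ and $\int_0^T|\dot f|\,dt=4E$, Duhamel's formula gives $U_BF=FU_h+\tilde O(E)$. Here $F$ is taken at $f=0$, and $U_h$ is the propagator of Eq. (12).

The gaps on either side of the pair exceed $g^3/2$. By Sec. III D, a projection within $\tilde O(s)$ of $\Pi$ commutes with $U'$, exactly in case (ii) and up to a negligible error in case (i). Hence

$$U'^nF=FU_2^n+\tilde O(s)\qquad(n\le N)$$

for one $2\times2$ unitary $U_2$ within $\epsilon$ of $U_h$. By Eq. (10), the resulting error in $\delta P_n$ has $\|\cdot\|_H^2=\tilde O(s\eta)$. It occurs with probability $\prec\eta^2$ and can be dropped. The main term has $\|\cdot\|_H^2$ equal to the splitting times the transition probability $p_n$ of $U_2$.

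Up to $\tilde O(\eta^2)$, the splitting is $\omega\Delta$ and the mean energy is $\omega m$. The pair therefore straddles zero when $2|m|<\Delta$, and these replacements cost $\tilde O(\eta^4)$ in total. Using Eq. (13), and omitting errors already shown to be irrelevant, we obtain

$$\mathbb E\,\overline{\|\delta P_n\|_H^2}\simeq\omega^3\sum_{x<y}\mathbb E\Big[1_{{\cal R}_{xy}}\iint_{2|m|<\Delta}\mu(\alpha_x+o(1))\,\mu(\alpha_y+o(1))\,\Delta\,\overline p_N\,du\,dm\Big].\tag{15}$$

The integral is cut off at a value of $\Delta$ between $R/4$ and $R$. For the core version in Eq. (9), a lower bound follows on inserting the smallest eigenvalue of $F^{\mathsf T}1_{B^\circ}F$.

### F. Response of one pair

For an admissible Hamiltonian, let $p^\pm$ be the supremum and infimum of $\overline p_N$ over unitaries within $\epsilon$ of its propagator. Define

$${\cal F}^\pm=\iint_{2|m|<\Delta<R}\Delta\,p^\pm\,du\,dm,\qquad\gamma=v/\sqrt b .$$

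The ideal model (3) is the case $\epsilon=0$, $R=\infty$, with the terms containing $\epsilon$ omitted below. For it, $\int{\cal F}^\pm\,dv/v=\Phi_N(a)$.

**Lemma 3.** *(a) With absolute constants, ${\cal F}^+\le Cb^3\min(\gamma,1/\gamma)^c+CR^3\epsilon^c$.*

*(b) Suppose that $a$ and $N$ converge in $(0,\infty]$, that $R/b\to\infty$, and that $(R/b)^3\epsilon^c\to0$. Then ${\cal F}^\pm/b^3$ converge, locally uniformly in $\gamma$, to a continuous function $\mathfrak f(\gamma)$ determined by the limits of $a$ and $N$. Moreover,*

$$\Phi_N(a)/b^3\to\int_0^\infty\mathfrak f(\gamma)\,\frac{d\gamma}\gamma\in(0,\infty).$$

*Proof.* Divide the range of $\Delta$ into the region $\Delta\le D=b$ and shells $D/2<\Delta\le D$ with $D=2b,4b,\dots$. Appendix B shows that on each,

$$\frac1D\int p^+du\le C\min\{\gamma^c,\gamma^{-c},(b/D)^4\}+C\epsilon^c .\tag{16}$$

The minimum is at most $\min(\gamma,1/\gamma)^{c/8}(b/D)^{7/2}$. Multiplying by $D^3$ and summing proves (a). Equation (16) also reduces (b) to bounded $\Delta/b$. The limit of $\Phi_N$ will follow by dominated convergence.

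A propagator in $SU(2)$ with eigenvalues $e^{\mp i\kappa}$ gives

$$p_n=|U_{12}|^2\,\frac{\sin^2n\kappa}{\sin^2\kappa}.\tag{17}$$

Hence $\overline p_N$ is continuous away from $U=\pm1$, uniformly in $N$. Also $\overline p_N\ge cp_1$, because $|\sin\kappa|\le|\sin n\kappa|+|\sin(n+1)\kappa|$.

#### 1. Crossover region

Suppose that $a$ has a finite limit. The propagator converges to that of Eq. (3). For the latter, $\cos\kappa$ is a non-constant entire function of $u$, so $U\ne\pm1$ almost everywhere. This proves convergence.

For positivity, take $u$ to be a non-zero integer $k$. To leading order in $v$, $p_1=\pi^2v^2J_k(a)^2$. These Bessel functions cannot all vanish when $a>0$.

#### 2. Strong field response

We need an adiabatic estimate. Let $\Delta(\theta)=\sqrt{z^2+\tilde v^2}$. On any time interval, the propagator in the instantaneous eigenbasis is

$$\exp\Big(-\tfrac i2\sigma_z\int\Delta(\theta)\,d\theta\Big)+O\Big(\sup\frac{bv}{\Delta(\theta)^3}\Big).\tag{18}$$

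To see this, let $\chi$ be the mixing angle and put $k=\chi'/\Delta(\theta)$. One integration by parts bounds the error by $C(\sup|k|+\int|k'|+\int|k\chi'|)$. Equation (14) gives $|k|\le Cbv/\Delta(\theta)^3$. Since $z$ is monotonic in $\sin\theta$, both integrals have the required bound.

Now let $a\to\infty$ and put $w=u/a$. For $|w|>1$ the evolution is adiabatic, and the criterion in Appendix B shows that $p^+\to0$ in measure.

For $0<|w|<1$, $z$ has two zeros in each period. Near either zero, rescaling time by $\sqrt a$ makes the Hamiltonian converge to the Landau–Zener model, whose transition probability is

$$P_{\rm LZ}=\exp\Big(-\frac{\pi\gamma^2}{2\sqrt{1-w^2}}\Big).$$

Outside windows of width $M/\sqrt a$, the error in Eq. (18) is $O(M^{-3})$. Letting $a\to\infty$ and then $M\to\infty$ gives the adiabatic-impulse form [18]. Up to a diagonal conjugation,

$$U={\cal L}'e^{-i\varphi_2\sigma_z}{\cal L}\,e^{-i\varphi_1\sigma_z}+o(1).$$

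The Landau–Zener matrices ${\cal L},{\cal L}'$ depend continuously on $(w,\gamma)$. The phases $\varphi_j$ are $\frac12\int\Delta(\theta)\,d\theta$ over the two arcs between the zeros.

Up to sign, the derivatives $\partial_u\varphi_j$ tend to $\pi/2\pm\arcsin w$. These are rationally independent for almost every $w$. On long but fixed intervals of $u$, the phases therefore approach an irrational linear flow, and so they equidistribute on the torus.

It follows that $p^\pm$ converge weakly in $w$ to $q_N(P_{\rm LZ})$. This is the average of $\overline p_N$, computed from Eq. (17) with

$$|U_{12}|^2=4P_{\rm LZ}(1-P_{\rm LZ})\sin^2\varphi,\qquad\cos\kappa=\sqrt{1-|U_{12}|^2}\,\cos\varphi',$$

over independent uniform angles $\varphi,\varphi'$. Thus $\mathfrak f(\gamma)=\int_{-1}^1w^2q_N\,dw$, which is positive and continuous. ∎

Integrating over $\gamma$ gives the coefficient of the cubic law:

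$$c_N=\frac13\int_0^\infty q_N(e^{-x})\,\frac{dx}x .$$

For one period, $q_1=2P_{\rm LZ}(1-P_{\rm LZ})$. For $N=\infty$, the $\varphi'$ average of $|U_{12}|^2/2\sin^2\kappa$ is $|U_{12}|/2$, so $q_\infty=\frac2\pi\sqrt{P_{\rm LZ}(1-P_{\rm LZ})}$. This proves Eq. (7).

### G. Counting pairs

We bound Eq. (15) above and below using $p^\pm$. Each integral is $O(R^3)$, so for each $(x,y)$ we may ignore events of probability at most $g$. By (S1), this includes the failure of ${\cal R}_{xy}$. The bounds no longer depend on $V_x,V_y$, and we give those sites fresh independent potentials.

Let $\psi_x^\circ$ be defined like $\psi_x$, but with only $x$ deleted. For a small $c$, set $\zeta_x=\sum_je^{c|j-x|}\psi_x^\circ(j)^2$. The values $\psi_x^\circ(j)$ are Green functions, so (S2) gives $\mathbb E\,\zeta_x^{1/8}\le C$. By the resolvent identity, a cut at distance $k$ changes $\psi_x^\circ$ by at most $e^{-ck}$ in this weighted norm, except with probability $Ce^{-ck}$.

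Since $|\tau_0|\ge C^{-(y-x)}$, every contributing pair has $y-x\ge c\ln(1/s)$, with $c$ independent of $\nu$. For small $\nu$ we may therefore compute $\alpha_x,Z_x,X_x$ from $\psi_x^\circ$, and likewise at $y$. Jensen's inequality gives $|X_x-x|\le C\ln\zeta_x$, which also disposes of the case $r<1$.

Put $S_{xy}=-\ln|\tau_0|$, $b_*=1+a_*$ and $S_*=-\ln(\omega\sqrt{b_*}/2)$. Then $\xi S_*/r_*\to1$, and

$$\gamma=e^{S_*-S_{xy}}\sqrt{\frac{b_*}{b\,Z_xZ_y}}.$$

For small $\nu$, the terms $R^3\epsilon^c$ in Lemma 3(a) sum to $o(b_*^3)$. The rest of ${\cal F}^+/b_*^3$ is at most

$$C\Big(1+\frac{y-x}{r_*}\Big)^4\big(\zeta_x^{1/100}+\zeta_y^{1/100}\big)\,e^{-c|S_{xy}-S_*|}.\tag{19}$$

The quantity $1/\tau_0$ is an entry of the transfer matrix between $x$ and $y$. By (S3), only separations $y-x=r_*[1+o(1)]$ contribute to the sum of Eq. (19).

For fixed $x$, consider the visits of $S_{xy}$ to a unit interval as $y$ increases. After one visit, (S3) bounds the conditional probability of another $j$ steps later by $Ce^{-cj}$. The number of visits thus has a uniformly bounded second moment. By reflection, the same holds at fixed $y$.

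The Cauchy–Schwarz inequality now shows that the mean of Eq. (19), summed over $x,y$ and divided by $\ell$, is bounded. It also shows that an event of small probability, attached to either endpoint, makes a uniformly small contribution. With arbitrarily small error we may therefore:

- keep $\zeta_x$, $\zeta_y$ and $|S_{xy}-S_*|$ bounded;
- keep $x,y$ farther than $2\sqrt\ell$ from the ends of $B$;
- keep $\alpha_x,\alpha_y$, whose laws have no atoms, away from the discontinuities of $\mu$;
- compute $\alpha$ and $Z$ from the potentials within a fixed distance $k$ of each endpoint.

On the remaining set, $a/a_*\to1$ and $F^{\mathsf T}1_{B^\circ}F\to1$. By Lemma 3(b), both quantities in Eq. (9), divided by $\ell\omega^3b_*^3$, reduce to

$$\sum_{y>x}\mathbb E\Big[\mu(\alpha_x)\mu(\alpha_y)\,\mathfrak f\Big(\frac{e^{S_*-S_{xy}}}{\sqrt{Z_xZ_y}}\Big)\Big].\tag{20}$$

Here $\mathfrak f$ may be cut off to have compact support in $(0,\infty)$.

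Condition on the potentials near the endpoints. Then $S_{xy}=\ln|\langle e',M_ne\rangle|$ with fixed vectors $e,e'$, and the sum runs over $n$. To apply (S4) we must remove directions nearly orthogonal to $e'$. Averaging over the last potential shows that $|\langle e',M_ne\rangle|\le e^{-j}\|M_{n-1}e\|$ has conditional probability $O(e^{-j})$, for almost every $e'$. The bound on visits also holds for $\ln\|M_{n-1}e\|$, so those directions contribute $O(e^{-j})$.

The conditional sum of $\mathfrak f$ therefore tends to $\xi\int\mathfrak f\,d\gamma/\gamma$. The factor $\sqrt{Z_xZ_y}$ drops out by scale invariance. The bound on visits is uniform in $e,e'$, which justifies averaging over the endpoint potentials.

The two endpoints are independent. Since $\partial_\lambda\alpha_x=Z_x$, the local density of states at $x$ is $\delta(V_x-\alpha_x(\lambda))$. Hence $\mathbb E\,\mu(\alpha_x)\to\rho$ as $k\to\infty$, and Eq. (20) tends to

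$$\rho^2\xi\int_0^\infty\mathfrak f(\gamma)\,\frac{d\gamma}\gamma=\rho^2\xi\,\lim\frac{\Phi_N(a_*)}{b_*^3}.$$

This proves Eq. (9) and the theorem. ∎

### H. Rabi oscillations

It remains to derive Eq. (6). Put $u=\Delta\cos\chi$ and $v=\Delta\sin\chi$, so that the measure in Eq. (4) becomes $\Delta^2d\Delta\,d\chi/\sin\chi$. Perturbation theory over one period gives

$$|U_{12}|=a\sin\chi\left[\frac{|\sin\pi\Delta|}{|\Delta^2-1|}+O(a)\right],\qquad\arg U_{11}=-\pi\Delta+O(a^2\sin^2\chi).$$

By Eq. (17), a bounded range of $\Delta$ that stays away from $\Delta=1$ contributes $O(a^2)$, uniformly in $n$.

At large $\Delta$, the iteration of Lemma 1 rotates the basis by $O(a\sin\chi/\Delta^2)$. It leaves an off-diagonal element $O(a\sin\chi\,e^{-c\Delta})$ and a phase whose slope in $\Delta$ is close to $\pi$. The region $\Delta>M$ thus contributes $O(a^2+ae^{-cM})$.

Only the neighborhood of $\Delta=1$ survives at order $a$. There, with $d=\Delta-1$ and $\omega_R=\frac a2\sin\chi$, Eq. (17) becomes Rabi's formula, and

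$$\int\frac{\omega_R^2}{\omega_R^2+d^2}\sin^2\!\Big(\pi n\sqrt{\omega_R^2+d^2}\Big)\,{\rm d}d=\frac{\pi\omega_R}2\int_0^{2\pi n\omega_R}J_0(y)\,dy .$$

The integral over $\chi$ follows from $\int_0^\pi\sin\chi\,J_0(x\sin\chi)\,d\chi=2\sin x/x$. The result is Eq. (6).

## IV. Discussion

We have found the leading low-frequency heating of an Anderson chain, from the first period to the Floquet late-time state. The disorder enters only through $\rho$ and $\xi$. A plot of $\overline{\Delta E}_N/L\rho^2\xi\omega^3$ against $Er_*/\omega$ must therefore approach the same curve for every disorder strength, with no adjustable parameter. That curve joins Rabi saturation directly to Landau–Zener absorption.

The result has limits. We prove no rate of convergence, and we expect it to be slow because $r_*/\xi$ grows only logarithmically. The sine-integral law is obtained by taking $\omega\to0$ before $a_*\to0$. The exceptional frequencies serve only to exclude multiphoton resonances between different clusters, and we do not know whether they are needed. Finally, the exponent $K$ is not optimized, and the fields ${\cal E}\gtrsim1/\ln(1/\Omega)$ of the enhanced dissipation regime lie outside the theorem. There a level can take part in several crossings per cycle, so the reduction to pairs no longer applies.

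## Appendix A: Floquet localization

We prove Lemma 2 by a fixed-energy multiscale argument, followed by the standard passage to all energies [19]. For an interval $S$, let ${\cal K}_S=-i\partial_t+H_S(t)$ act on periodic functions. Let $G_S(x,y;\lambda)$ be the operator-valued blocks of its resolvent, and let ${\cal G}_S(\lambda)$ be the norm of the block joining the two ends of $S$.

**Wegner estimate.** The spectrum is $\omega$-periodic, so take $|\lambda|\le1$. In the vector-potential gauge, $\|H_S(t)\|\le C$. An eigenvector with eigenvalue near $\lambda$ then has at least half its weight on $C/\omega$ Fourier modes. Spectral averaging over $V_x$ [20], for each site and each of these modes, gives

$$\mathbb P\{{\rm dist}(\lambda,{\rm spec}\,{\cal K}_S)<\delta\}\le C|S|\delta/\omega .\tag{A1}$$

**Initial scale.** Let $|S|=\ell_0=\lfloor\ell^{1/10}\rfloor$. By (S1), (S2) and (A1), the following hold with probability at least $0.99$: all level spacings of $H_S$ exceed $\ell_0^{-3}$; each eigenstate obeys $|\varphi_j(x)|\le\ell_0^3e^{-c|x-x_j|}$ for some center $x_j$; and ${\rm dist}(\lambda,{\rm spec}\,{\cal K}_S)\ge\omega^2$.

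Apply Lemma 1 to the projection $\Pi$ onto the states centered in the left half, with $Y=\pm\frac c2\sum_jx_j|\varphi_j\rangle\langle\varphi_j|$. The identity $Q=Q\Pi(1-Q+\Pi)^{-1}$ and part (c) give $\|Q\delta_{\rm right}\|\prec e^{-c\ell_0}$. Similarly, $\|(1-Q)\delta_{\rm left}\|\prec e^{-c\ell_0}$.

The operator $-i\partial_t+\tilde H$ commutes with $Q$ and is negligibly close to ${\cal K}_S$. Hence ${\cal G}_S\le\epsilon_0$, with $\epsilon_0$ negligible.

**Induction.** Set $\ell_k=3^k\ell_0$ and $\epsilon_{k+1}=\epsilon_k^{3/2}$. Let $\pi_k$ be the probability that ${\cal G}_S>\epsilon_k$ at length $\ell_k$.

Suppose that two of the three thirds of an interval satisfy the bound at scale $k$. Apply the resolvent identity at their boundary bonds. This bounds ${\cal G}_S$ by $\epsilon_k^2$ times at most three factors $1+\|({\cal K}_{S'}-\lambda)^{-1}\|$, where each $S'$ is a union of thirds. Using (A1) with $\delta=2\epsilon_k^{1/6}$ gives

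$$\pi_{k+1}\le3\pi_k^2+C\ell_k\epsilon_k^{1/6}/\omega .$$

By induction, $\pi_k\le\frac16\exp[-(3/2)^k]$. Once $\ell_k\ge\ell_0^2$, both $\pi_k$ and $\epsilon_k$ are at most $q=\exp(-\ell_k^{1/6})$.

**All quasienergies.** Choose $k$ with $|x-y|/9<\ell_k\le|x-y|/3$, and put $\delta=q^{1/10}$. Consider an interval of length $\ell_k$ adjacent to $x$. Except with probability $\sqrt q$, the set of $\lambda$ with ${\cal G}_S>q$ has measure at most $\omega\sqrt q$ per period. At distance at least $\delta/2$ from the spectrum, the resolvent has Lipschitz constant $4\delta^{-2}$. So ${\cal G}_S\le C\sqrt q\,\delta^{-2}$ at *every* $\lambda$ at distance at least $\delta$ from the spectrum.

Now express a Floquet state at $x$ through the resolvent of $[x-\ell_k,x+\ell_k]\cap\Lambda$, and factor that resolvent at the bonds next to $x$. A side that reaches the end of $\Lambda$ contributes nothing. The root mean square of $\psi(x,t)$ is at most $Cq^{1/5}$, unless the quasienergy is within $\delta$ of the spectrum of this interval or of one of its two flanks.

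The corresponding spectra at $x$ and $y$ are independent. By (A1), they are $2\delta$-separated except with probability $C\ell_k^2\delta/\omega$. Every Floquet state is then small at $x$ or at $y$. Finally, $|\psi(x,t)|$ has Lipschitz constant at most 2 in $t$, which converts the mean-square bound into a uniform one. ∎

## Appendix B: Tails of the pair response

We prove Eq. (16), using the following criterion.

Suppose that, on boundedly many intervals within $|u|\le D$, the propagator is $e^{-i\kappa(u)\sigma_z}+O(\delta)$. Suppose also that on each interval, for some $u_0$,

$$c|u-u_0|/D-C\delta\le|\kappa'(u)|\le C .$$

Then $\int p^+du\le CD(\delta+\epsilon)^{1/4}$.

To prove this, put $h=(\delta+\epsilon)^{1/2}$. By Eq. (17), $p^+\le Ch^2$ wherever $|\sin\kappa|\ge h$. Remove the points with $|u-u_0|\le D\sqrt h$. Elsewhere $\kappa$ passes $O(D)$ multiples of $\pi$ with slope at least $c\sqrt h$. Thus $|\sin\kappa|<h$ only on a set of measure $O(D\sqrt h)$.

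**Adiabatic tail, $\gamma\ge1$.** Equation (18) applies over the whole period, with $\delta=\gamma^{-2}+\epsilon$ and $\kappa=\frac12\int\Delta(\theta)\,d\theta$. In the ideal model,

$$\kappa'=\frac12\int_0^{2\pi}\frac{u+a\sin\theta}{\sqrt{(u+a\sin\theta)^2+v^2}}\,d\theta .$$

After symmetrizing under $\theta\to-\theta$, the integrand has the sign of $u$. Its modulus is at least $c|u|/(|u|+v)$ wherever $2a|\sin\theta|\le|u|+v$. This holds on a fraction at least $c(|u|+v)/D$ of the cycle, so $|\kappa'|\ge c|u|/D$. By Eq. (14) and monotonicity in $z$, admissible corrections weaken this bound by at most $C\epsilon$. The criterion applies.

**Diabatic tail, $\gamma\le1$.** Put $\delta=\max(\gamma,\epsilon)^{1/2}$, which we may assume small. Remove the values of $u$ within $4\delta b$ of $0$ or $\pm a$. For the others, $\sigma_z$ is conserved up to $O(\delta)$ throughout the period.

If $b\le\delta^{-2}$, this follows from $v\le\delta$. Otherwise, $|\partial_\theta z|\ge cb\sqrt\delta$ wherever $|z|\le\sqrt b$. The integral of $\tilde v$ over those times is therefore $O(\delta^{3/2})$. At all other times Eq. (18) has error $O(\gamma)$, and the eigenbasis is within $O(\gamma)$ of the $\sigma_z$ basis.

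Duhamel's formula now gives $\partial_uU=-i\pi U\sigma_z+O(\delta)$. The criterion applies with $\kappa=-\arg U_{11}$ and $\kappa'=\pi+O(\delta)$.

**Large splitting.** We may assume that $D/b$ exceeds a large constant. If $D\ge\epsilon^{-1/2}$, the argument for the adiabatic tail applies with $\delta=Cb/D^2+\epsilon$, and it gives $C\epsilon^{1/8}$.

If $D<\epsilon^{-1/2}$, the Hamiltonian is within $C\sqrt\epsilon$ of the ideal one. Apply $cD$ steps of the iteration in Lemma 1 to the ideal model. In a basis within $O(b/D^2)$ of the initial eigenbasis, its propagator is $e^{-i\kappa\sigma_z}+O(e^{-cD})$.

The construction is holomorphic for $u$ in discs of radius $cD$, where $\kappa-\pi\Delta=O(b)$. Cauchy's estimates give

$$\kappa'=\pi u/\Delta+O(b/D),\qquad\kappa''=\pi v^2/\Delta^3+O(b/D^2).$$

Thus $|\kappa'|\ge c$ for $|u|\ge v$, and $\kappa''\ge c/D$ for $|u|\le v$. The criterion applies in the rotated basis. Returning to the original basis changes $\sqrt{p_n}$ by $O(b/D^2)$, so

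$$\frac1D\int p^+du\le C\big(b^2/D^4+e^{-cD}+\epsilon^{1/8}\big).$$

Since $b\ge1$, the three bounds together give Eq. (16). ∎
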